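# Smooth compactifications of parabolic Deligne–Lusztig varieties and their coverings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonnafé and Rouquier constructed a normal, rationally smooth compactification of the Deligne–Lusztig covering attached to a maximal torus. We treat the covering attached to an arbitrary Levi subgroup, whose Galois group is in general non-abelian of order divisible by the characteristic. We construct compatible equivariant compactifications of the covering and of its base that are smooth and projective, with simple normal crossings boundary. The main step is a log resolution of the action map of a reductive group, valid in every characteristic.

## 1. Introduction

A *good compactification* of a smooth variety is a smooth projective variety that contains it as a dense open subset, with complement a simple normal crossings (snc) divisor.

Let $G$ be a connected reductive group over $\overline{\mathbb F}_p$, and let $F:G\to G$ be an isogeny some power of which is a Frobenius endomorphism. Let $L$ be an $F$-stable Levi subgroup. Let $P_i=LV_i$, for $0\le i\le r$ with $r\geq1$, be parabolic subgroups with Levi subgroup $L$ and unipotent radicals $V_i$, such that $P_r=F(P_0)$. Put

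$$Y=\{(g_0V_0,\dots,g_rV_r)\ :\ g_{i-1}^{-1}g_i\in V_{i-1}V_i,\ \ g_rV_r=F(g_0)V_r\},$$

$$X=\{(g_0P_0,\dots,g_rP_r)\ :\ g_{i-1}^{-1}g_i\in P_{i-1}P_i,\ \ g_rP_r=F(g_0)P_r\}.$$

The group $G^F\times L^F$ acts on $Y$, and $Y\to X$ is an $L^F$-torsor. For $r=1$, the variety $Y=\{gV_0: g^{-1}F(g)\in V_0F(V_0)\}$ defines Lusztig induction from $L$ to $G$ [Lu]. Longer sequences occur in [BDR]. When $L$ is a torus, these are the varieties $\mathbf Y(\mathbf w)\to\mathbf X(\mathbf w)$ of [BR].

### Previous results

Suppose that $L$ is a torus.

* Deligne and Lusztig constructed a good compactification $\overline{\mathbf X}(\mathbf w)$ of $X$ [DL, 9.11].
* Bonnafé and Rouquier described its normalization $\overline{\mathbf Y}(\mathbf w)$ in $Y$ [BR]. They showed that it is projective and rationally smooth, and they determined its boundary strata and stabilizers. They also showed that it is singular already for a Coxeter element of $\mathrm{GL}_3$.
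* The covering has degree prime to $p$, so Abhyankar's lemma and toroidal resolution give a good compactification of $Y$. I claim no novelty for this case.

Later work on these compactifications includes [Wa], [GS] and [Mu].

If $L$ is not a torus, then $p$ divides $|L^F|$, and the argument by tameness is not available. Apart from particular examples, I know of no earlier construction of a good compactification of $Y$, or of $X$, in this case.

### New results

**Theorem A.** *For all $G,F,L,P_0,\dots,P_r$ as above, there are a $G^F$-equivariant good compactification $\overline X$ of $X$ and a $G^F\times L^F$-equivariant good compactification $\overline Y$ of $Y$ with the following properties.*

1. *The covering $Y\to X$ extends to a morphism $\overline Y\to\overline X$. The induced morphism $\overline Y/L^F\to\overline X$ is an isomorphism over $X$.*
2. *The stabilizer in $L^F$ of any point of $\overline Y$ lies in a Borel subgroup of $L$. In particular it has a normal Sylow $p$-subgroup with abelian quotient.*
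3. *In the setting of [BR], one has $\overline X=\overline{\mathbf X}(\mathbf w)$, and $\overline Y$ is an equivariant resolution of $\overline{\mathbf Y}(\mathbf w)$.*

There is no restriction on $p$ or on the size of the finite field, and the Suzuki and Ree groups are included.

The morphism $\overline Y\to\overline X$ is not finite in general. The $\mathrm{GL}_3$ example shows that finiteness is incompatible with smoothness and (3). I do not obtain closed formulas for the boundary strata like those of [BR].

The main step is the following theorem. Regular compactifications of a reductive group are recalled in §2.3.

**Theorem B.** *Let $k$ be any algebraically closed field. Let $G$ be a connected reductive group over $k$ with a regular compactification $\overline G$, and let $K$ be a connected linear algebraic group. Let $Z$ be a $G\times K$-equivariant good compactification of a connected variety $Z^\circ$. Assume that the logarithmic tangent bundle of $Z$ is globally generated. Let $G\times G\times K$ act on $G\times Z^\circ$ by*

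$$(g_1,g_2,\kappa)\cdot(g,z)=(g_1gg_2^{-1},\,g_2\kappa z).$$

*Then $G\times Z^\circ$ has an equivariant good compactification $\Xi$ such that $(g,z)\mapsto(g,z,gz)$ extends to a morphism $\Xi\to\overline G\times Z\times Z$.*

It has further consequences.

**Theorem C.** *In (1) and (3) the ground field is any algebraically closed field. In (2) and (4), $(G,F)$ is as in Theorem A. Let $P,Q$ be arbitrary parabolic subgroups of $G$, and let $\overline G$ be a regular compactification.*

1. *Every $G$-orbit in $G/P\times G/Q$ has an equivariant good compactification mapping onto its closure. The same holds for every $P$-orbit in $G/Q$.*
2. *For every $G$-orbit $\mathcal O\subset G/P\times G/F(P)$, the generalized Deligne–Lusztig variety $\{x\in G/P:(x,Fx)\in\mathcal O\}$ has a $G^F$-equivariant good compactification mapping to $G/P$.*
3. *The variety $G^2=G^3/G$ has a $G^3$-equivariant good compactification on which both projections and the multiplication extend to morphisms to $\overline G$.*
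4. *The group $G$ has a $G\times G^F$-equivariant good compactification on which the identity and the Lang map $z\mapsto F(z)z^{-1}$ extend to morphisms to $\overline G$.*

In characteristic zero, Theorem B and parts (1) and (3) follow from equivariant resolution of singularities, so their content lies in characteristic $p$. For $\mathrm{PGL}_n$ and its wonderful compactification, toroidal compactifications as in (3) and (4) are due to L. Lafforgue [La]. Over $\mathbb C$, Knutson [Kn] constructed canonical torus-equivariant orbifold log resolutions of Richardson varieties.

### Sources of the ideas

We prove Theorem B by compactifying a space of $\mathbb G_m$-orbits by broken orbits, as in [Th] and [Kn]. The variety on which $\mathbb G_m$ acts is built from a $G$-bundle on chains of projective lines, of the kind used by Martens and Thaddeus [MT]. The breaking of an orbit is described by Drinfeld's space of maps from a degenerating hyperbola [DG]. The final intersection with the graph of $F$ is a logarithmic version of the transversality argument of [DL] and [BR]. Passing from the multiplication to the Lang map is Lafforgue's strategy.

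## 2. Tools

In §§2–4 the ground field $k$ is algebraically closed of any characteristic. Groups acting on varieties are smooth linear algebraic groups.

A *pair* is a smooth quasi-projective variety $A$ with a dense open subset $A^\circ$, its *interior*, whose complement $\partial A$ is an snc divisor. Write $\mathcal T_A=T_A(-\log\partial A)$. A morphism of pairs $f:A\to Z$ is a morphism with $f(A^\circ)\subset Z^\circ$. It has a differential $df:\mathcal T_A\to f^*\mathcal T_Z$. A group acting on a pair is required to preserve the interior, so its Lie algebra maps to $H^0(A,\mathcal T_A)$.

We use two resolution theorems, both valid in every characteristic.

**Toroidal resolution** ([Wł], first theorem of the introduction; see also [IT, 3.3.16]). A strict toroidal embedding $E^\circ\subset E$ has a projective modification by a pair with interior $E^\circ$. The construction commutes with smooth morphisms, the boundary being pulled back. It is therefore equivariant for any group acting on $(E,E^\circ)$.

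**Destackification** ([Be, Theorem 1.2]). Let $\mathcal X$ be a smooth stack of finite type with finite inertia and diagonalizable stabilizers, equipped with an ordered snc divisor. There is a sequence of blow-ups in smooth nowhere dense centres, and of root constructions along components of the divisor, after which the coarse space is smooth and the total divisor on it is snc. The total divisor includes the exceptional divisors. The sequence is functorial for smooth stabilizer-preserving morphisms.

### 2.1. Equalizers

**Lemma 1.** *Let $f,f':A\to Z$ be morphisms of pairs. Suppose that*

$$df-df':\mathcal T_A(a)\to\mathcal T_Z(f(a))$$

*is surjective at every closed point $a$ with $f(a)=f'(a)$. Then $E^\circ=\{a\in A^\circ:f(a)=f'(a)\}$ is the interior of a pair $E$ with a projective morphism $E\to A$ extending the inclusion. Any group acting on the pair $A$ and preserving $E^\circ$ acts compatibly on $E$. If $\partial Z=\varnothing$, one can take $E=\{a\in A:f(a)=f'(a)\}$.*

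*Proof.* Give $A$ and $Z$ their divisorial log structures. Let $E_1$ be the equalizer of $f$ and $f'$ in the category of fine log schemes. We check that $E_1$ is log smooth by the lifting criterion [K1, §3].

Let $S_0\subset S$ be an exact closed immersion of affine fine log schemes, with square-zero ideal $I$. Let $a_0:S_0\to A$ satisfy $fa_0=f'a_0$. Since $A$ is log smooth, $a_0$ has a lift $a:S\to A$. The lifts $fa$ and $f'a$ differ by a section of $(fa_0)^*\mathcal T_Z\otimes I$. Changing $a$ by a section $v$ of $a_0^*\mathcal T_A\otimes I$ changes this difference by $(df-df')v$. By the hypothesis we can make the difference zero.

The saturation $E_2\to E_1$ is finite and log étale. Thus $E_2$ is fine, saturated and log smooth. It is finite over $A$ and has Zariski charts [Og, III.2.1]. By [K1, 3.5] and [K2], it is a strict toroidal embedding of the locus where its log structure is trivial, and this locus is dense. This locus is the preimage of $A^\circ$, namely $E^\circ$.

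Consequently $E_2$ is the normalization of the closure of $E^\circ$ in $A$. Any group as in the statement therefore acts on it. Let $E$ be its toroidal resolution.

If $\partial Z=\varnothing$, the hypothesis says that the restriction of $(f,f')$ to each stratum of $A$ is transverse to the diagonal of $Z\times Z$. This gives the last assertion. ∎

### 2.2. Torus quotients

**Lemma 2.** *Let a torus $\mathbb T$ and a connected group $H$ have commuting actions on a pair $\mathcal M$, with $\mathcal M^\circ\cong\mathbb T\times U$ as a $\mathbb T$-variety. Suppose there is a projective $\mathbb T$-equivariant morphism $\mathcal M\to N^s$, where $N^s$ is the stable locus of a linearized $\mathbb T$-action on a projective variety $N$ with no strictly semistable points.*

*Then $U$ has an $H$-equivariant good compactification $\overline U$ such that every $\mathbb T$-invariant morphism from $\mathcal M$ to a variety induces a morphism from $\overline U$.*

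*Proof.* The action on $N^s$ is proper with projective quotient [MFK]. Hence the same is true for $\mathcal M$. So $\mathcal X=[\mathcal M/\mathbb T]$ is smooth, has finite inertia and diagonalizable stabilizers, and has projective coarse space. Order the boundary components and destackify. Let $\overline U$ be the resulting coarse space.

A root construction does not change the coarse space. Blowing up an ideal $I$ changes it by the projective morphism $\operatorname{Proj}\bigoplus_m q_*I^m$, where $q$ is the coarse space map. Thus $\overline U$ is projective.

Functoriality for $U\to\mathcal X$ and $U\to\operatorname{Spec}k$ shows that all centres lie over the boundary. So $\overline U$ is a good compactification of $U$.

The action and the projection $H\times\mathcal X\to\mathcal X$ are smooth and stabilizer-preserving. As $H$ is connected, they pull back the boundary to the same ordered divisor. By functoriality the action lifts, and it passes to $\overline U$. The last assertion is the universal property of the coarse space. ∎

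### 2.3. Regular compactifications

Let $G$ be connected reductive, with a maximal torus $T$ of dimension $m$. A *regular compactification* of $G$ is a smooth projective toroidal $G\times G$-equivariant embedding $S$ of $G$. We use the following standard facts [BK, §6.2].

**(R1)** Every normal projective equivariant embedding of $G$ is dominated by a regular one. In particular, regular compactifications exist.

**(R2)** The variety $S$ corresponds to a smooth fan subdividing a Weyl chamber in $X_*(T)_{\mathbb R}$. A smooth projective subdivision of this fan gives a regular compactification dominating $S$.

**(R3)** The variety $S$ is a good compactification of $G$. It is covered by $G\times G$-translates of open sets $U^-\times\mathbb A^m\times U^+$, one for each maximal cone, where $U^\pm$ are opposite maximal unipotent subgroups. We call such a translate $\Omega$ a *chart*. Its boundary is $\tau_1\cdots\tau_m=0$, where the $\tau_j$ are the coordinates of $\mathbb A^m$. The inclusion of its interior in $G$ has the form

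$$g=a\,\lambda_1(\tau_1)\cdots\lambda_m(\tau_m)\,a'.\tag{1}$$

Here $a,a':\Omega\to G$ are morphisms, and $\lambda_1,\dots,\lambda_m$ is the basis of $X_*(T)$ spanning the cone.

It follows from (R3) that $\mathcal T_\Omega$ is trivial. Using the actions of $U^-T$ and $U^+$, it also follows that $\mathfrak g\oplus\mathfrak g$ generates $\mathcal T_S$.

**(R4)** The stabilizer of a point of $S$ under right multiplication by $G$ lies in a Borel subgroup.

Indeed, $S$ maps to the wonderful compactification of $G_{\rm ad}$. The orbits there are $(G\times G)\times^{Q^-\times Q}M_{\rm ad}$, for opposite parabolics $Q^-,Q$ with Levi subgroup $M$ [Sp, §1]. The right stabilizers on such an orbit are conjugate to $Z(M)R_u(Q)$.

## 3. Proof of Theorem B

We may assume $G\neq1$. Put $H=G\times G\times K$. Let $\mathfrak h=H^0(Z,\mathcal T_Z)$, a finite-dimensional $G$-module.

Subdivide the fan of $\overline G$ by the kernels of the nonzero weights of $\mathfrak h$, and take a smooth projective refinement. By (R2) we obtain a regular compactification $S$ dominating $\overline G$ with the following property.

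$(*)$ *For each chart of $S$ and each weight $\chi$ of $\mathfrak h$, the integers $\langle\chi,\lambda_j\rangle$, $1\le j\le m$, are all $\ge0$ or all $\le0$.*

### Step 1. A family of chains

Order the components of $\partial S$. Start with $S\times\mathbb P^1$, with coordinate $u$ on $\mathbb P^1$. For each boundary component in turn, blow up its copy in the strict transform of $S\times\{0\}$. Call the result $C$. It is smooth and projective. The group $G\times G$ acts on it, and so does $\mathbb G_m$, by scaling $u$.

On a chart $\Omega$, number the $\tau_j$ according to the chosen order. The blow-ups have centres $(u,\tau_1)$, then $(u/\tau_1,\tau_2)$, and so on. So $C|_\Omega$ is covered by the following open sets:

* $C^\infty=\Omega\times\mathbb A^1$, with coordinate $1/u$;
* for $1\le j\le m$, the set $C_j=\{x_jy_j=\tau_j\}\subset\Omega\times\mathbb A^2$, where $x_j=u/(\tau_1\cdots\tau_{j-1})$ and $y_j=\tau_1\cdots\tau_j/u$;
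* $C^0=\Omega\times\mathbb A^1$, with coordinate $u/(\tau_1\cdots\tau_m)$.

Thus $C$ is a good compactification of $G\times\mathbb G_m$. The form $du/u$ and a basis of logarithmic forms on $\Omega$ make up a basis of logarithmic forms on each of these sets. Hence

$$\mathcal T_C\ \text{is $\mathbb G_m$-equivariantly trivial over }\Omega.\tag{2}$$

As $\Omega$ varies, the sets $C^0$ glue to an open subset of $C$ that is the total space of a line bundle on $S$. The same holds for $C^\infty$. We keep the same names for these global sets. Their intersection is $G\times\mathbb G_m$. Inside $C_j$ we have

$$C_j\cap C^\infty=\{\tau_1\cdots\tau_{j-1}x_j\ne0\},\qquad C_j\cap C^0=\{y_j\tau_{j+1}\cdots\tau_m\ne0\}.$$

So the complement of $C'=C^0\cup C^\infty$ has codimension at least two.

### Step 2. A torsor on the chains

Glue the trivial right $G$-torsors on $C^0$ and $C^\infty$, with sections $e^0$ and $e^\infty$, by the rule $e^0=e^\infty g$ at $(g,u)\in G\times\mathbb G_m$. This gives a torsor on $C'$.

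We make it equivariant. The group $\mathbb G_m$ preserves both sections. If $(g_1,g_2)$ sends $c$ to $c'$, it sends $e^0(c)$ to $e^0(c')g_2$ and $e^\infty(c)$ to $e^\infty(c')g_1$.

By (1), the two expressions

$$e_j=e^\infty a\,\lambda_j(x_j)\prod_{i<j}\lambda_i(\tau_i)=e^0a'^{-1}\,\lambda_j(y_j)^{-1}\prod_{i>j}\lambda_i(\tau_i)^{-1}\tag{3}$$

agree. The first is regular on $C_j\cap C^\infty$ and the second on $C_j\cap C^0$. So the torsor is trivial on $C_j\cap C'$.

A morphism from a smooth variety to the affine variety $G$ extends uniquely across a closed subset of codimension at least two. Applying this to transition functions, the torsor extends to a Zariski locally trivial torsor $\mathcal E$ on $C$. For the same reason the action of $\mathbb G_m\times G\times G$ extends to $\mathcal E$.

Over $\Omega$, the sections $e^\infty a,\ e_1,\dots,e_m,\ e^0a'^{-1}$ differ by $T$-valued functions. Formula (3) gives $s\cdot e_j(c)=e_j(sc)\lambda_j(s)^{-1}$ for $s\in\mathbb G_m$. So these sections define a $\mathbb G_m$-equivariant reduction of $\mathcal E$ to $T$.

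Consider the line bundle associated with this reduction and a character $\chi$. Its weight is $-\langle\chi,\lambda_j\rangle$ at the fixed points of $C_j$, and $0$ at those of $C^0$ and $C^\infty$. By $(*)$ we conclude:

$(**)$ *Over $\Omega$, the bundle $\mathcal E\times^G\mathfrak h$ is a direct sum of $\mathbb G_m$-equivariant line bundles. For each summand, the weights at the fixed points are all $\ge0$ or all $\le0$.*

Now put

$$\pi:B=\mathcal E\times^GZ\longrightarrow C.$$

The variety $B$ is projective, because $Z$ has a $G$-linearized ample line bundle. It is a connected pair with an action of $\mathbb G_m\times H$. Using $e^0$, its interior is $B^\circ=G\times\mathbb G_m\times Z^\circ$, and $H$ acts there as in the theorem. The point $(g,u,z)$ has coordinates $(g,u,gz)$ with respect to $e^\infty$. There is an equivariant exact sequence

$$\pi^*(\mathcal E\times^G\mathfrak h)\longrightarrow\mathcal T_B\longrightarrow\pi^*\mathcal T_C\longrightarrow0,\tag{4}$$

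because $\mathfrak h$ generates $\mathcal T_Z$.

### Step 3. The stable loci

Embed $B$ equivariantly in $\mathbb P(\bigoplus_c\Lambda_c)$, where $\mathbb G_m$ acts on $\Lambda_c$ with weight $c$. For $b\in B$, let $\mu^-(b)$ and $\mu^+(b)$ be the least and greatest $c$ for which the $\Lambda_c$-component of $b$ is nonzero. They are the weights of the fixed points $\lim_{s\to0}sb$ and $\lim_{s\to\infty}sb$.

Let $c_0<\dots<c_n$ be the weights of the fixed points. Define

$$B_i=\{\mu^-\le c_{i-1},\ \mu^+\ge c_i\}\quad(1\le i\le n),$$

$$B^{ss}_i=\{\mu^-\le c_i\le\mu^+\}\quad(1\le i<n).$$

By the Hilbert–Mumford criterion, $B_i$ is both the stable and the semistable locus for the linearization shifted by $(c_{i-1}+c_i)/2$. Likewise $B_i^{ss}$ is a semistable locus, so it has a good quotient. It contains $B_i\cup B_{i+1}$. These open sets are $H$-stable, since $H$ is connected and commutes with $\mathbb G_m$.

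The fixed locus of weight $c_0$ is irreducible, being the image of the open set $\{\mu^-=c_0\}$ under a linear projection. That open set meets $\pi^{-1}(C^0)=C^0\times Z$. So the fixed locus of weight $c_0$ is the zero section $S\times Z$ of $C^0\times Z$, and $B_1$ is the complement of that section in $C^0\times Z$. Similarly, $B_n$ is the complement of the zero section in $C^\infty\times Z$.

There are also fixed points over the nodes of the chains, so $n\ge2$. We have $B^\circ\subset B_1\cap B_n\subset B_i$ for all $i$. Finally, we have $\mathbb G_m$-invariant morphisms

$$B_1\to S\times Z,\quad (g,u,z)\mapsto(g,z),\qquad\qquad B_n\to S\times Z,\quad(g,u,z)\mapsto(g,gz).\tag{5}$$

### Step 4. Breaking an orbit once

For $t\in k$, let $R_t=\{xy=t\}\subset\mathbb A^2$, with the action $s\cdot(x,y)=(sx,s^{-1}y)$. For $1\le i<n$, let $\Gamma_i$ be the closure of

$$\Gamma_i^\circ=\{(t,\,t\cdot b',\,b'):t\in\mathbb G_m,\ b'\in B^\circ\}$$

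in $\mathbb A^1\times B_i\times B_{i+1}$. Let $\rho:\Gamma_i\to B_i$ and $\rho':\Gamma_i\to B_{i+1}$ be the projections.

**Lemma 3.**

*(a) The variety $\Gamma_i$ is a pair with interior $\Gamma_i^\circ$, and $(\rho,\rho')$ is finite.*

*(b) For each $\gamma=(t,b,b')\in\Gamma_i$ there is an equivariant morphism $h:R_t\to B$ with $h(t,1)=b$ and $h(1,t)=b'$, having the following property. For every invariant section $\sigma$ of $h^*\mathcal T_B$, there is $v\in\mathcal T_{\Gamma_i}(\gamma)$ with*

$$d\rho(v)=\sigma(t,1),\qquad d\rho'(v)=\sigma(1,t).$$

*Proof.* Over $t\neq0$, the coordinates $(t,b')$ identify $\Gamma_i$ with $\mathbb G_m\times(B_i\cap B_{i+1})$, which is a pair. There we take for $h$ the orbit map, and $v=(0,\sigma(1,t))$.

*The space of hyperbolas.* Let $W$ be an affine $\mathbb G_m$-variety. Let $\widetilde W$ be the functor sending a $k[t]$-algebra $D$ to the set of equivariant morphisms

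$$h:\operatorname{Spec}D[x,y]/(xy-t)\to W.$$

Suppose first that $W=\mathbb A^d$, with coordinates satisfying $\xi_j(sb)=s^{w_j}\xi_j(b)$. Put $w^\pm=\max(\pm w,0)$. Then $h^*\xi_j=\eta_j\,x^{w_j^+}y^{w_j^-}$ for unique $\eta_j\in D$. So $\widetilde W$ is the affine space with coordinates $t,\eta_1,\dots,\eta_d$, and

$$\xi_j(h(t,1))=t^{w_j^+}\eta_j,\qquad \xi_j(h(1,t))=t^{w_j^-}\eta_j.\tag{6}$$

In particular $h\mapsto(t,h(t,1),h(1,t))$ is a closed immersion into $\mathbb A^1\times W\times W$.

Embedding a general $W$ in a representation, we see that $\widetilde W$ is always a closed subscheme of $\mathbb A^1\times W\times W$. Over $t\ne0$ it is the graph of the action. An equivariant étale morphism $W\to W'$ induces an étale morphism $\widetilde W\to\widetilde{W'}$. Indeed, infinitesimal lifts exist and are unique, and uniqueness makes them equivariant.

*Finiteness.* Let $(t,b,b')$ lie in the closure of $\Gamma_i^\circ$ in $\mathbb P^1\times B_i\times B_{i+1}$. Then $b$ and $b'$ have the same image in the good quotient of $B_i^{ss}$. So they lie in a common invariant affine open subset $W\subset B_i^{ss}$.

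If $t=0$, then $(0,b,b')\in\widetilde W$. This gives a morphism $h:R_0\to W$. The point $o=h(0,0)$ is fixed and lies in $B_i^{ss}$, so it has weight $c_i$. Moreover

$$\lim_{s\to\infty}sb=o=\lim_{s\to0}sb'.$$

If $t=\infty$, the same argument with $b$ and $b'$ exchanged gives $\mu^-(b)=c_i$. This contradicts $b\in B_i$. Hence $(\rho,\rho')$ is proper. It is also affine, so it is finite.

*Local structure at $t=0$.* Every invariant open neighbourhood of $o$ contains $h(R_0)$. The components of $\partial B$ are invariant. So after shrinking $W$ around $o$, we can choose homogeneous étale coordinates $\xi_1,\dots,\xi_d$ on $W$ in which the boundary is $\prod_{j\in J}\xi_j=0$.

Then $t,\eta_1,\dots,\eta_d$ are étale coordinates on $\widetilde W$. By (6), the set $\Gamma_i^\circ\cap\widetilde W$ is the dense open subset $t\prod_{j\in J}\eta_j\neq0$. So $\Gamma_i$ coincides with $\widetilde W$ near $\gamma$. This proves (a).

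Put $\theta_j=\xi_j\partial_{\xi_j}$ for $j\in J$, and $\theta_j=\partial_{\xi_j}$ for $j\notin J$. The invariant sections of $h^*\mathcal T_B$ have the basis

$$\sigma_j=\theta_j\quad(j\in J),\qquad\sigma_j=x^{w_j^+}y^{w_j^-}\theta_j\quad(j\notin J).$$

By (6), the vector $v_j=\eta_j\partial_{\eta_j}$ for $j\in J$, respectively $v_j=\partial_{\eta_j}$ for $j\notin J$, has the property required for $\sigma_j$. This proves (b). ∎

### Step 5. Transversality

Put $A=\Gamma_1\times\dots\times\Gamma_{n-1}$. Define morphisms of pairs $f,f':A\to B_2\times\dots\times B_{n-1}$ by

$$f(\gamma)=(\rho'(\gamma_{i-1}))_{2\le i\le n-1},\qquad f'(\gamma)=(\rho(\gamma_i))_{2\le i\le n-1}.$$

If $n=2$, the target is a point. We check the hypothesis of Lemma 1.

At a point where $f=f'$, write $\gamma_i=(t_i,b_i,b_{i+1})$. Let $h_i:R_{t_i}\to B$ be given by Lemma 3. The morphism $B\to S$ is $\mathbb G_m$-invariant, so the images of all the $h_i$ lie over one point of $S$. Choose a chart $\Omega$ containing that point.

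For an equivariant vector bundle $\mathcal F$ on $B|_\Omega$, define

$$\delta_{\mathcal F}:\bigoplus_{i=1}^{n-1}H^0(R_{t_i},h_i^*\mathcal F)^{\mathbb G_m}\longrightarrow\bigoplus_{i=2}^{n-1}\mathcal F(b_i),\qquad(\sigma_i)\longmapsto\big(\sigma_{i-1}(1,t_{i-1})-\sigma_i(t_i,1)\big)_i.$$

By Lemma 3(b), it suffices to show that $\delta_{\mathcal T_B}$ is surjective.

The curves $R_t$ are affine and $\mathbb G_m$ is linearly reductive. So the source and target of $\delta_{\mathcal F}$ are exact functors of $\mathcal F$. Surjectivity of $\delta_{\mathcal F}$ therefore passes to quotients and extensions. By (2), (4) and $(**)$, it suffices to treat a line bundle $\mathcal F$ whose weights at the fixed points are all $\ge0$ or all $\le0$.

If $t_i\neq0$, the invariant sections of $h_i^*\mathcal F$ map isomorphically to both $\mathcal F(b_i)$ and $\mathcal F(b_{i+1})$.

If $t_i=0$, let $w$ be the weight of $\mathcal F$ at $h_i(0,0)$. Choose a homogeneous section $e$ of $h_i^*\mathcal F$ that is nonzero at the origin. Its zero set is closed, invariant and misses the origin, so it is empty. The invariant sections are spanned by $x^we$ if $w\ge0$, and by $y^{-w}e$ if $w\le0$.

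Thus, if all weights are $\ge0$, every evaluation $\sigma_i\mapsto\sigma_i(1,t_i)$ is surjective. We reach any element of the target by taking $\sigma_{n-1}=0$ and choosing $\sigma_{n-2},\dots,\sigma_1$ successively.

If all weights are $\le0$, every evaluation $\sigma_i\mapsto\sigma_i(t_i,1)$ is surjective. We then take $\sigma_1=0$ and choose $\sigma_2,\dots,\sigma_{n-1}$ successively. In both cases $\delta_{\mathcal F}$ is surjective.

### Step 6. Conclusion

The group $H$ acts diagonally on $A$. The torus $\mathbb T=\mathbb G_m^n$ acts on the factor $\Gamma_i$ by

$$(t,b,b')\mapsto(s_its_{i+1}^{-1},\ s_ib,\ s_{i+1}b').$$

Both actions preserve the locus $f=f'$. Lemma 1 gives a pair $\mathcal M$, projective over $A$, with an action of $\mathbb T\times H$.

A point of $\mathcal M^\circ$ consists of points $b_i=(g,u_i,z)\in B^\circ$ with common $g$ and $z$, and with $t_i=u_i/u_{i+1}$. Hence

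$$\mathcal M^\circ\cong\mathbb T\times G\times Z^\circ.$$

By Lemma 3(a), the morphism $\mathcal M\to B_1\times\dots\times B_n$ is projective. By Step 3, its target is the stable locus of a linearized $\mathbb T$-action on $B^n$ with no strictly semistable points.

Lemma 2 now gives an $H$-equivariant good compactification $\Xi$ of $G\times Z^\circ$. The morphisms (5) induce $\Xi\to S\times Z\times Z$, and $S$ maps to $\overline G$. This proves Theorem B. ∎

## 4. Parabolic subgroups with a common Levi subgroup

Fix a Levi subgroup $L\subset G$ and a regular compactification $\overline L$. For a parabolic subgroup $P=LV$, write $x\mapsto\bar x$ for the projection $P\to L$, and put

$$Z_P=G\times^P\overline L.$$

This is a good compactification of $G/V$. The group $G\times L$ acts on it by $(g,l)\cdot z=gzl^{-1}$. The action of $\mathfrak g$ generates the tangent bundle of $G/P$, and $\mathfrak l\oplus\mathfrak l$ generates $\mathcal T_{\overline L}$. Therefore

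$$\mathfrak g\oplus\mathfrak l\ \text{ generates }\ \mathcal T_{Z_P}.\tag{7}$$

For parabolic subgroups $P_i=LV_i$, put

$$O(P_0,\dots,P_r)=\{(g_iV_i)_i:g_{i-1}^{-1}g_i\in V_{i-1}V_i\},$$

$$\mathcal O(P_0,\dots,P_r)=\{(g_iP_i)_i:g_{i-1}^{-1}g_i\in P_{i-1}P_i\}.$$

The first variety is an $L$-torsor over the second. For two parabolics $P=LV$ and $P'=LV'$, they are $G/(V\cap V')$ and $G/(P\cap P')$.

Call $(P,P')$ *elementary* if both lie in a parabolic subgroup $Q$ with Levi subgroup $M\supset L$, and $P\cap M$ and $P'\cap M$ are opposite in $M$. The following reduction is standard.

**Lemma 4.** *Any $P,P'$ with Levi subgroup $L$ are joined by a sequence $P=R_0,\dots,R_m=P'$ whose consecutive terms form elementary pairs, and for which the projections*

$$O(R_0,\dots,R_m)\to O(P,P'),\qquad\mathcal O(R_0,\dots,R_m)\to\mathcal O(P,P')$$

*are isomorphisms.*

*Proof.* For a rational cocharacter $\nu$, let $P(\nu)$ be the parabolic subgroup whose roots are those that are $\ge0$ on $\nu$. Write $P=P(\lambda)$ and $P'=P(\mu)$, with $\lambda$ and $\mu$ central in $L$. Let $R_0,\dots,R_m$ be the successive parabolics with Levi subgroup $L$ met along the segment $[\lambda,\mu]$.

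At a transition point $\nu$, the roots that change sign are exactly those of $Z_G(\nu)$ outside $L$. So consecutive terms form elementary pairs, with $Q=P(\nu)$.

By induction, it suffices to prove $O(P,R,P')\cong O(P,P')$ whenever $R=LU$ is met along the segment. A root that is positive at both ends is positive in between, so $V\cap V'\subset U$. A root that is positive somewhere on the segment is positive at one end, so

$$\mathfrak u=(\mathfrak u\cap\mathfrak v)+(\mathfrak u\cap\mathfrak v').$$

The fibre of $O(P,R,P')\to G/U$ over the base point is $U/(U\cap V)\times U/(U\cap V')$. The $U$-orbit of its base point is open by the displayed equality. It is closed because $U$ is unipotent. So the fibre is $U/(V\cap V')$, and $O(P,R,P')=G/(V\cap V')$. Dividing by $L$ gives the assertion for $\mathcal O$. ∎

**Proposition 5.** *Let $(P,P')$ be elementary. There are a $G\times L$-equivariant good compactification $\overline O$ of $O(P,P')$ and a $G$-equivariant good compactification $\overline{\mathcal O}$ of $\mathcal O(P,P')$ such that the natural maps extend to morphisms*

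$$\overline O\to Z_P\times Z_{P'},\qquad\overline O\to\overline{\mathcal O},\qquad\overline{\mathcal O}\to G/P\times G/P'.$$

*Proof.* It suffices to treat $M$ and then apply $G\times^Q(-)$, with $Q$ acting through $M$. So assume that $P$ and $P'$ are opposite. Then $O(P,P')=G$ and $\mathcal O(P,P')=G/L$.

*(i) A compactification of $V$.* Apply Theorem B to the diagonal action of $G$ on $Z_P\times Z_{P'}$, with $K=L\times L$. This is allowed by (7). We obtain a good compactification $\Xi$ of the variety of triples $(g,z,z')\in G\times G/V\times G/V'$, on which the maps $z,z',gz,gz'$ extend.

The morphism

$$\phi=(z,z',gz):\Xi\to Z_P\times Z_{P'}\times Z_P$$

is equivariant for $H=G\times G\times L\times L$. The orbit map of the point $e=(V,V',V)$ is

$$(g_1,g_2,l,l')\mapsto(g_2l^{-1}V,\ g_2l'^{-1}V',\ g_1l^{-1}V).$$

It is smooth, because $\mathfrak g=\mathfrak v\oplus\mathfrak l\oplus\mathfrak v'$.

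Put $\overline V=\phi^{-1}(e)$. The action map $H\times\overline V\to\Xi$ is a base change of this orbit map, so it is smooth. Hence $\overline V$ is a good compactification of $\overline V\cap\Xi^\circ=V$.

The group $P$ acts on $\overline V$ through $x\mapsto(x,\bar x,\bar x,\bar x)\in H$. On $V$ the action is $x*v=xv\bar x^{-1}$. The map $gz'$ restricts to a morphism of pairs

$$\psi:\overline V\to Z_{P'},\qquad\psi(v)=vV'\ \ (v\in V),\qquad\psi(x*v)=x\,\psi(v)\,\bar x^{-1}.$$

Set $\overline{\mathcal O}=G\times^P\overline V$. Its interior is identified with $G/L$ by $[g,v]\mapsto gvL$. It maps to $G/P$, and through $\psi$ to $G/P'$.

*(ii) A compactification of $P$.* Apply Theorem B, written for right actions, to the action of $L$ on $Z_{P'}$, with $K=G$. We obtain a good compactification $\Xi'$ of the variety of pairs $(z',l)\in G/V'\times L$. The maps $z'$, $l$ and $z'l$ extend to morphisms to $Z_{P'}$, $\overline L$ and $Z_{P'}$. The group $G\times L\times L$ acts on $\Xi'$, with

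$$(g,l_1,l_2)\cdot(z',l)=(gz'l_1^{-1},\ l_1ll_2^{-1}).$$

By (7) and equivariance, the differential of $z':\Xi'\to Z_{P'}$ is everywhere surjective. So Lemma 1 applies to the two morphisms $\psi$ and $z'$ from $\overline V\times\Xi'$ to $Z_{P'}$. It gives a good compactification $\overline P$ of

$$\{(v,vV',l)\}\cong P,\qquad(v,vV',l)\mapsto vl.$$

Let $(x,l_2)\in P\times L$ act on $\overline V$ through $x$, and on $\Xi'$ through $(x,\bar x,l_2)$. This preserves the displayed set, on which it acts by $vl\mapsto x\,vl\,l_2^{-1}$. Thus $\overline P$ is $P\times L$-equivariant. By construction, the three maps

$$vl\mapsto v\in\overline V,\qquad vl\mapsto l\in\overline L,\qquad vl\mapsto vlV'\in Z_{P'}$$

extend to equivariant morphisms on $\overline P$.

*(iii) Conclusion.* Set $\overline O=G\times^P\overline P$, a good compactification of $G$. The three morphisms above induce the required morphisms to $\overline{\mathcal O}$, $Z_P$ and $Z_{P'}$. ∎

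## 5. Proofs of Theorems A and C

We need two observations about $F$.

First, $dF$ is nilpotent on $\mathfrak g$, because a power of $F$ is a Frobenius endomorphism. So $1-dF$ is invertible on $\mathfrak g$, and on $\mathfrak l$ when $L$ is $F$-stable.

Second, let $L$ be $F$-stable and let $\overline L'$ be a regular compactification. The normalization of the closure of $\{(l,F(l))\}$ in $\overline L'\times\overline L'$ is a normal projective equivariant embedding of $L$. By (R1), there is a regular compactification $\overline L$ such that

$$\mathrm{id}_L\text{ and }F\text{ both extend to morphisms }\overline L\to\overline L'.\tag{8}$$

### Proof of Theorem A

By Lemma 4 we may refine the sequence, without changing $Y\to X$, so that every $(P_{i-1},P_i)$ is elementary.

Choose $\overline L$ and $\overline L'$ as in (8). Put $Z_i=G\times^{P_i}\overline L$ and $Z_r'=G\times^{P_r}\overline L'$. We get morphisms of pairs

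$$\iota:Z_r\to Z_r',\qquad F:Z_0\to Z_r'.$$

The first is $G\times L$-equivariant. The second is equivariant along the endomorphism $F$ of $G\times L$.

Let $\overline O_i\to\overline{\mathcal O}_i$ be given by Proposition 5 for $(P_{i-1},P_i)$, with morphisms $\alpha_i:\overline O_i\to Z_{i-1}$ and $\beta_i:\overline O_i\to Z_i$. Define

$$f,f':\prod_{i=1}^r\overline O_i\longrightarrow Z_1\times\dots\times Z_{r-1}\times Z_r',$$

$$f=(\beta_1,\dots,\beta_{r-1},\iota\beta_r),\qquad f'=(\alpha_2,\dots,\alpha_r,F\alpha_1).$$

Their equalizer in the interior is $Y$.

An element $(\xi_1,\dots,\xi_r)\in(\mathfrak g\oplus\mathfrak l)^r$ defines a logarithmic vector field on $\prod\overline O_i$. At a point where $f=f'$, its image under $df-df'$ is the value of the vector field on the target defined by

$$(\xi_1-\xi_2,\ \dots,\ \xi_{r-1}-\xi_r,\ \xi_r-dF(\xi_1)).\tag{9}$$

The endomorphism (9) of $(\mathfrak g\oplus\mathfrak l)^r$ is bijective, since $1-dF$ is invertible. By (7), applied to both $\overline L$ and $\overline L'$, the map $df-df'$ is surjective. Lemma 1 gives a $G^F\times L^F$-equivariant good compactification $\overline Y$ of $Y$, with a morphism to $\prod\overline O_i$.

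Now replace $\overline O_i$ by $\overline{\mathcal O}_i$, the target by $\prod_{i=1}^rG/P_i$, and $\mathfrak g\oplus\mathfrak l$ by $\mathfrak g$. The same computation applies, and the target has empty boundary. So the ordinary equalizer $\overline X\subset\prod\overline{\mathcal O}_i$ is a $G^F$-equivariant good compactification of $X$.

*Property (1).* The composite $\overline Y\to\prod\overline O_i\to\prod\overline{\mathcal O}_i$ extends $Y\to X$. By density it lands in $\overline X$, and it is $G^F$-equivariant and $L^F$-invariant. Since $Y\to X$ is proper, $Y$ is closed in the preimage of $X$. It is also dense there, so it equals that preimage. Finally $Y/L^F=X$.

*Property (2).* There is an $L^F$-equivariant morphism $\overline Y\to Z_0$. The group $L$ preserves each fibre of $Z_0\to G/P_0$, and acts on it as on $\overline L$ by right multiplication. Apply (R4).

*Property (3).* Let $T_*\subset B_*$ be the $F$-stable torus and Borel subgroup of [BR], and let $\mathbf w=(s_1,\dots,s_r)$ be a sequence of simple reflections. By Lang's theorem, choose $h$ with $h^{-1}F(h)=\dot s_1\cdots\dot s_r$. Put

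$$h_i=h\dot s_1\cdots\dot s_i,\qquad L=hT_*h^{-1},\qquad P_i=h_iB_*h_i^{-1}.$$

Right translation by the $h_i$ identifies $Y\to X$ with $\mathbf Y(\mathbf w)\to\mathbf X(\mathbf w)$.

Each $(P_{i-1},P_i)$ is already elementary, with $M$ of semisimple rank one. In Proposition 5, $\overline V$ is then a smooth compactification of $\mathbb A^1$, so it is $\mathbb P^1$. Therefore $\overline{\mathcal O}_i$ is the variety of pairs of Borel subgroups in relative position $1$ or $s_i$, and $\overline X=\overline{\mathbf X}(\mathbf w)$.

As $\overline Y$ is normal, $\overline Y\to\overline X$ factors through the normalization $\overline{\mathbf Y}(\mathbf w)$. The resulting morphism is projective, equivariant, and an isomorphism over $Y$. ∎

### Proof of Theorem C

(1) After conjugating $Q$, the orbit is $G/(P\cap Q)$. Choose a maximal torus in $P\cap Q$, and write $P=P(\lambda)$ and $Q=P(\mu)$. For a large integer $N$, put

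$$P_1=P(N\lambda+\mu)\subset P,\qquad Q_1=P(\lambda+N\mu)\subset Q.$$

These have the common Levi subgroup $Z_G(\lambda,\mu)$, and $P_1\cap Q_1=P\cap Q$. So the orbit is $\mathcal O(P_1,Q_1)$.

Take a sequence $R_0,\dots,R_m$ from $P_1$ to $Q_1$ as in Lemma 4. Using Proposition 5, form

$$\overline{\mathcal O}=\overline{\mathcal O}_1\times_{G/R_1}\overline{\mathcal O}_2\times_{G/R_2}\dots\times_{G/R_{m-1}}\overline{\mathcal O}_m.$$

Each $\overline{\mathcal O}_j\to G/R_{j-1}$ is a Zariski locally trivial bundle of projective pairs. Hence $\overline{\mathcal O}$ is a good compactification of the orbit. It is equivariant and maps to $G/P\times G/Q$. Its fibre over the base point of $G/P$ gives the statement for $P$-orbits.

(2) Take $\overline{\mathcal O}$ from (1). Apply Lemma 1 to $\mathrm{pr}_2$ and $F\circ\mathrm{pr}_1$, as morphisms $\overline{\mathcal O}\to G/F(P)$. The hypothesis holds because $1-dF$ is invertible on $\mathfrak g$.

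(3) Apply Theorem B with $Z=\overline G$, and with $K=G$ acting on the right.

(4) By (8), choose a regular compactification $S$ such that the identity and $F$ extend to morphisms $\iota,F:S\to\overline G$. Let $\Xi$ be given by (3) for $S$. It compactifies $\{(a,z)\}=G^2$, and $G^3$ acts by

$$(a,z)\mapsto(g_1ag_2^{-1},\ g_2zg_3^{-1}).$$

Put $f=\iota(az)$ and $f'=F(z)$. At a point where they agree, $df-df'$ sends the vector field of $(\xi_1,0,\xi_3)\in\mathfrak g^3$ to that of $(\xi_1,\ \xi_3-dF(\xi_3))\in\mathfrak g^2$. These generate $\mathcal T_{\overline G}$.

Lemma 1 gives a good compactification of $\{(F(z)z^{-1},z)\}\cong G$, on which $a$ and $z$ extend to morphisms to $\overline G$. It is equivariant for $G\times G^F$, embedded in $G^3$ by $(g,\gamma)\mapsto(F(g),g,\gamma)$. ∎
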